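# THE CHROMATIC TOWER FOR THE ALGEBRAIC $K$-THEORY OF SPACES

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend the Dundas–Goodwillie–McCarthy theorem to categories of finite cohomological dimension and use it to determine the algebraic $K$-theory of the $E(n)$-local sphere. The answer is explicit after inverting $p$, for all $p$ and $n$, and is given integrally by topological cyclic homology when $p>n+1$. Waldhausen's chromatic convergence conjecture follows away from $p$.

## 1. Introduction

The fundamental theorem for Waldhausen's functor $A(X)$ comes from a localization sequence: inverting a self-map changes $K$-theory by the $K$-theory of the objects on which that map is nilpotent. Klein and Williams [KW] described the nil-terms of $A(X\times S^1)$ in these terms.

Waldhausen [W] proposed to take $A(*)=K(S)$ itself apart by sequences of the same kind, with $p,v_1,v_2,\dots$ as the self-maps. They form a tower

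$$K(S_{(p)})\to\cdots\to K(L_2S)\to K(L_1S)\to K(\mathbb Q),$$

where $L_n$ is localization at the Johnson–Wilson theory $E(n)$. He conjectured that the tower converges.

Convergence is known if each $L_nS$ is replaced by its connective cover [MS], or if $K$ is replaced by $TC$ [BMY]. Levy [Le] determined the stage $n=1$. We know of no calculation of the higher stages, even rationally. The ring $L_nS$ is not connective, so trace methods do not apply to it. Its homotopy ring is not regular, so dévissage does not apply either.

We use instead a category $\mathcal C_n$ of finite synthetic spectra, defined in §5. It carries a natural self-map $\tau$. Inverting $\tau$ gives the perfect $L_nS$-modules. Killing $\tau$ gives the bounded derived category $\bar{\mathcal C}_n$ of finitely generated $E(n)_*E(n)$-comodules. Let $N_n$ be the homotopy fiber of $K(\mathcal C_n)\to K(\bar{\mathcal C}_n)$.

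**Main Theorem.** *For every prime $p$ and every $n\ge1$ there is a homotopy fiber sequence*

$$N_n\to K(L_nS)\to K(\mathbb Z_{(p)})\vee\Sigma K(\mathbb F_p),$$

*and the following statements hold.*

1. *The homotopy groups of $N_n$ are $p$-power torsion.*
2. *If $p>n+1$, the cyclotomic trace identifies $N_n$ with the homotopy fiber of $TC(\mathcal C_n)\to TC(\bar{\mathcal C}_n)$. Moreover $\pi_iN_n=0$ for $i<2-n^2-n$.*
3. *The map*
$$K(S_{(p)})[1/p]\to\operatorname{holim}_n\big(K(L_nS)[1/p]\big)$$
*is an equivalence. It comes from a pro-isomorphism on each homotopy group.*

For example, $K_*(L_nS)\otimes\mathbb Q$ is $K_*(\mathbb Z_{(p)})\otimes\mathbb Q$ with one further copy of $\mathbb Q$ in degree $1$. Statement (3) also gives Waldhausen's conjecture after completion at any prime $\ell\ne p$. We do not settle its $p$-primary part.

The proof rests on an extension of trace methods. The terms in it are defined in §2.

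**Theorem 1.1.** *Let $\mathcal M$ have dimension at most $d$, and let $\mathcal M\to\mathcal N$ be a $1$-extension. Then the square of $K$-theories and topological cyclic homologies of compact objects*

$$\begin{array}{ccc}K(\mathcal M)&\to&TC(\mathcal M)\\ \downarrow&&\downarrow\\ K(\mathcal N)&\to&TC(\mathcal N)\end{array}$$

*is homotopy cartesian, and its vertical fibers are $(2-d)$-connective.*

*Remark.* The case $d=0$ is the theorem of [DGM], in the form given by Elmanto and Sosnilo [ES]. Levy [Le] proved a version for $(-1)$-connective rings. Bachmann, Khan, Ravi and Sosnilo [BKRS] treated stacks that are locally quotients by nice groups. The stable form of the nil-category of [KW] is an example with $d=1$.

The construction in Proposition 3.2 is that of Land and Tamme [LT1], [LT2]. Efimov [Ef] uses a related improvement of connectivity in the dual setting of dévissage. Presenting a stable category as a quotient of one generated by an additive category is also the theme of [SW]. The complex in §4 is a variant of the Hopkins–Ravenel–Smith complex [R, Ch. 8]. The argument of §5 is modelled on Quillen's treatment of filtered rings [Q, §6].

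## 2. Preliminaries

Categories are $\infty$-categories, $K$ is non-connective $K$-theory, and $\hom$ is the mapping spectrum. An object is *$k$-connective* if its homotopy vanishes in degrees below $k$. A functor is $k$-connective if it takes connective objects to $k$-connective ones.

A *localizing invariant* $T$ takes Verdier sequences, up to idempotent completion, to fiber sequences. It need not preserve filtered colimits. If $\mathcal M$ is compactly generated, $T(\mathcal M)$ is the value on its compact objects. If $f\colon\mathcal M\to\mathcal N$ preserves colimits and compact objects, $T(f)$ is the fiber of $T(\mathcal M)\to T(\mathcal N)$.

All $t$-structures on presentable categories are taken to be accessible, right complete and compatible with filtered colimits.

**Definition 2.1.** A presentable stable category $\mathcal M$ with a $t$-structure has *dimension at most $d$* if it is generated by a set $\mathcal G$ of compact connective objects such that:

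* (D1) every connective object receives a map, epimorphic on $\pi_0$, from a sum of objects of $\mathcal G$;
* (D2) $\hom(G,-)$ is $(-d)$-connective for every $G\in\mathcal G$.

By (D2), an object which is $k$-connective for all $k$ is zero.

Modules over a connective ring $R$ have dimension $0$. The $t$-power torsion $R[t]$-modules, whose compact objects are the perfect $R$-modules with a nilpotent endomorphism, have dimension at most $1$. Here one takes the objects $R[t]/t^j$ as generators.

**Definition 2.2.** A functor $f\colon\mathcal M\to\mathcal N$ is an *extension* if it has a right adjoint $u$ which is conservative, $t$-exact and colimit preserving. It is a *$k$-extension* if, in addition, the fiber $I$ of the unit $\mathrm{id}\to uf$ is $k$-connective.

The modules over a connective, colimit preserving monad on $\mathcal M$ form an extension of $\mathcal M$, with the $t$-structure detected by the forgetful functor.

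**Lemma 2.3.** *If $\mathcal M$ has dimension at most $d$, then so does any extension $\mathcal N$ of it.*

*Proof.* The objects $fG$ are compact and connective, and they generate $\mathcal N$. Condition (D2) follows from $\hom(fG,Z)=\hom(G,uZ)$. If $\bigoplus G_i\to uZ$ is epimorphic on $\pi_0$, then so is its adjoint $\bigoplus fG_i\to Z$. □

For a small additive category $\mathcal P$, let $\operatorname{Mod}\mathcal P$ be the category of additive presheaves of spectra. An additive functor $g\colon\mathcal P\to\mathcal Q$ is *$1$-connected* if it is essentially surjective and its maps of mapping spaces are bijective on $\pi_0$ and surjective on $\pi_1$.

Say that $T$ is *$c$-truncating*, where $c\in\mathbb Z\cup\{\infty\}$, if $T(g_!)$ is $c$-connective for every such $g$. We need three examples.

* $K$ is $2$-truncating. For rings this is Waldhausen's connectivity estimate, together with the fact that the non-positive $K$-groups depend only on $\pi_0$ (see [LT1, §2]). The general case follows by passing to filtered colimits.
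* The fiber $K^{\rm inf}$ of the trace $K\to TC$ is $\infty$-truncating [DGM], [ES].
* The invariant
$$K'(\mathcal C)=\operatorname{fib}\big(K(\mathcal C)\to K(\mathcal C\otimes\mathbb Q)\big)[1/p]$$
is $\infty$-truncating on $p$-local categories. Indeed, the relative $K$-theory of a $1$-connected map of connective $p$-local rings is $p$-local, and its rationalization is the relative $K$-theory of the rationalized rings [Go], [DGM].

## 3. Trace methods in finite dimension

We first treat highly connected extensions. We then show how to trade one degree of $T$ for one degree of connectivity.

**Proposition 3.1.** *Let $\mathcal M$ have dimension at most $d$, and let $f\colon\mathcal M\to\mathcal N$ be a $(d+1)$-extension. Then there is a $1$-connected functor $g$ of additive categories such that $T(f)\simeq T(g_!)$ for every localizing invariant $T$.*

*Proof.* Let $\mathcal P\subset\mathcal M$ be the full subcategory of finite sums of objects of $\mathcal G$. Let $\mathcal Q\subset\mathcal N$ be the full subcategory on their images, and let $g\colon\mathcal P\to\mathcal Q$ be the restriction of $f$. For $G,G'\in\mathcal P$, the fiber of

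$$\hom(G',G)\to\hom(G',ufG)\tag{1}$$

is $\hom(G',IG)$. This is $1$-connective by (D2), so $g$ is $1$-connected.

Consider the square of left Kan extensions

$$\begin{array}{ccc}\operatorname{Mod}\mathcal P&\xrightarrow{\ g_!\ }&\operatorname{Mod}\mathcal Q\\ {\scriptstyle L}\downarrow&&\downarrow{\scriptstyle L'}\\ \mathcal M&\xrightarrow{\ f\ }&\mathcal N.\end{array}\tag{2}$$

The right adjoint of $L$ is $jY=\hom(-,Y)$, which preserves colimits. It is also fully faithful. On connective parts this is the Gabriel–Popescu theorem [Lu, C.2.1.6], which applies by (D1) and separatedness. The stable statement follows by right completeness. The same holds for the right adjoint $j'$ of $L'$.

We claim that (2) is a pullback. The comparison functor to the pullback has the right adjoint

$$(Y,\ Z,\ fY\simeq L'Z)\ \mapsto\ jY\times_{jufY}g^*Z.\tag{3}$$

Since (1) is an isomorphism on negative homotopy groups, the square

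$$\begin{array}{ccc}\tau_{\ge0}\hom(-,G)&\to&\tau_{\ge0}\hom(-,ufG)\\ \downarrow&&\downarrow\\ \hom(-,G)&\to&\hom(-,ufG)\end{array}$$

is cartesian. This says that the unit of the adjunction is an equivalence on representables. All functors involved preserve colimits, so the comparison functor is fully faithful.

The functor $L$ inverts the left vertical map of the last square, and hence the right one. Thus the natural map $Lg^*\to uL'$ is an equivalence on representables, and therefore everywhere. It follows that $L$ takes the object (3) to $Y$. If (3) vanishes, then $Y=0$, hence $g^*Z=0$, hence $Z=0$. So the right adjoint is conservative, and the claim follows.

By Tamme's theorem [T, Thm. 18], a localizing invariant takes a square of small stable categories to a cartesian square whenever its Ind-completion is a pullback along a functor with fully faithful right adjoint. Apply this to the compact objects of (2). □

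**Proposition 3.2.** *Let $\mathcal M$ have dimension at most $d$, and let $f\colon\mathcal M\to\mathcal N$ be a $k$-extension with $k\ge0$. Then there are categories $\mathcal K$ and $\mathcal R$ of dimension at most $d$, a factorization*

$$\mathcal M\xrightarrow{\ b\ }\mathcal K\xrightarrow{\ f'\ }\mathcal N$$

*of $f$, and a functor $\nabla\colon\mathcal R\to\mathcal N$, with the following properties:*

* *$b$ is a $2k$-extension;*
* *$\nabla$ is a $(k+1)$-extension;*
* *$T(f')\simeq\Omega T(\nabla)$ for every localizing invariant $T$.*

*Proof.* Put $B=uf$. Let $\mathcal L$ be the category of triples

$$Y=(Y_1,\ Y_2,\ \phi\colon uY_1\to uY_2),\qquad Y_1,Y_2\in\mathcal N.$$

The functors $Y\mapsto uY_1$ and $Y\mapsto uY_2$ preserve colimits and are jointly conservative. Their left adjoints are $X\mapsto(fX,fBX)$ and $X\mapsto(0,fX)$. So $\mathcal L$ is compactly generated.

*The category $\mathcal K$.* Define $w\colon\mathcal L\to\mathcal M$ by $wY=\operatorname{fib}\phi$. Its left adjoint is the cofiber of the map between the two left adjoints above, namely

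$$bX=(fX,\ \Sigma fIX).$$

The structure map of $bX$ is the composite $BX\to\Sigma IX\to\Sigma BIX$. Taking fibers gives a cofiber sequence

$$I^2X\to X\to wbX,\tag{4}$$

whose first map is the composite $I^2X\to IX\to X$.

Let $\mathcal K\subset\mathcal L$ be the localizing subcategory generated by the image of $b$. The functor $w$ is conservative on $\mathcal K$, so $\mathcal K$ is the category of modules over the connective monad $wb$. By (4), $b\colon\mathcal M\to\mathcal K$ is a $2k$-extension.

*The category $\mathcal R$.* The right orthogonal of $\mathcal K$ is the category $\mathcal R$ of triples in which $\phi$ is an equivalence. Give it the $t$-structure detected by $vY=Y_2$. The reflection of $Y$ into $\mathcal R$ is the colimit of the sequence

$$Y^0=Y,\qquad Y^{r+1}=\operatorname{cofib}(bwY^r\to Y^r).$$

Indeed, the successive fibers lie in $\mathcal K$, and each map $wY^r\to wY^{r+1}$ is null by the triangle identity. The same identity and (4) give $wY^{r+1}\simeq\Sigma^2I^2wY^r$.

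The left adjoint $\iota$ of $v$ sends $Z$ to the reflection of $(0,Z)$. Suppose $Z$ is connective, and take $Y=(0,Z)$. Then $wY^0=\Sigma^{-1}uZ$, so every $wY^r$ is $(-1)$-connective. The cofiber of $Y_2^r\to Y_2^{r+1}$ is $\Sigma^2fIwY^r$, which is $(k+1)$-connective. Therefore

$$\operatorname{cofib}(Z\to v\iota Z)\ \text{ is }(k+1)\text{-connective}.\tag{5}$$

The functor $\iota$ is an extension, so $\mathcal R$ has dimension at most $d$.

Let $\Delta\colon\mathcal N\to\mathcal R$ be the diagonal, and let $\nabla$ be its left adjoint. Since $v\Delta=\mathrm{id}$, we have $\nabla\iota\simeq\mathrm{id}$. Applying $v$ to the unit $\iota Z\to\Delta\nabla\iota Z$ gives a retraction of $Z\to v\iota Z$. By (5), its fiber is $(k+1)$-connective. Every connective object of $\mathcal R$ is a realization of objects $\iota Z$ with $Z$ connective. So $\nabla$ is a $(k+1)$-extension.

*Comparison.* Let $\mathcal L_0$ be the arrow category of $\mathcal N$. This is the construction above applied to the identity of $\mathcal N$. The evident functor $\mathcal L_0\to\mathcal L$ has a left adjoint, which induces a map of localization sequences

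$$\begin{array}{ccccc}\mathcal K&\to&\mathcal L&\to&\mathcal R\\ {\scriptstyle f'}\downarrow&&\downarrow&&\downarrow{\scriptstyle\nabla}\\ \mathcal N&\to&\mathcal L_0&\to&\mathcal N.\end{array}$$

Here $f'b\simeq f$, as one sees on right adjoints.

Both $\mathcal L$ and $\mathcal L_0$ contain $\mathcal N$ as the objects $(0,Z)$, with quotient $\mathcal N$ given by $Y\mapsto Y_1$. The middle functor is the identity on this subcategory and on this quotient. It is therefore a $T$-equivalence, and $T(f')\simeq\Omega T(\nabla)$. □

**Theorem 3.3.** *Let $T$ be $c$-truncating, let $\mathcal M$ have dimension at most $d$, and let $f\colon\mathcal M\to\mathcal N$ be a $1$-extension. Then $T(f)$ is $(c-d)$-connective. If $\mathcal M$ is $p$-local, the hypothesis on $T$ is needed only for $p$-local additive categories.*

*Proof.* We show, for all $\mathcal M$ of dimension at most $d$ at once, that $T(f)$ is $(c-d-1+k)$-connective for every $k$-extension with $1\le k\le d+1$. The case $k=d+1$ is Proposition 3.1.

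For smaller $k$, Proposition 3.2 gives a fiber sequence

$$T(b)\to T(f)\to\Omega T(\nabla).$$

Both $b$ and $\nabla$ are $(k+1)$-extensions, because $2k\ge k+1$. The assertion follows by descending induction on $k$. If $\mathcal M$ is $p$-local, then so is every category in the argument. □

Taking $T=K^{\rm inf}$ and $T=K$ proves Theorem 1.1. Nilpotent ideals on $\pi_0$ can be allowed as well.

**Corollary 3.4.** *Let $\mathcal M$ be presentably monoidal of finite dimension, with the connective objects forming a monoidal subcategory. Let $A\to B$ be a map of connective algebras which is surjective on $\pi_0$, with nilpotent kernel. Then every $\infty$-truncating invariant, in particular $K^{\rm inf}$, inverts $\operatorname{Mod}_A\to\operatorname{Mod}_B$.*

*Proof.* By Theorem 3.3 we may replace any connective algebra by its $\pi_0$. So assume that $A$ and $B$ are discrete and, by induction, that the kernel $J$ has square zero.

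Apply Proposition 3.2 with $k=0$. Since $\nabla$ is a $1$-extension, $T(f')=0$. The monad $wb$ is $\mathcal M$-linear, so it is given by an algebra $B'$ under $A$. By (4), $\pi_0B'=A/J^2=A$. Hence $T(b)=0$ as well. □

## 4. A complex of Steinberg type

Fix $p$ and $n$. Write $E=E(n)$ and $I_h=(p,v_1,\dots,v_{h-1})$, with $v_0=p$. A *comodule* is a graded $E_*E$-comodule. We use the following results of Hovey and Strickland [HSt].

* Every comodule is the union of its finitely generated subcomodules, and every non-zero comodule has a non-zero primitive.
* Every finitely generated comodule has a finite filtration whose quotients are shifts of the $E_*/I_h$, for $0\le h\le n$.
* The primitives of $E_*/I_h$ are $\mathbb Z_{(p)}$ for $h=0$, $\mathbb F_p[v_h]$ for $0<h<n$, and $\mathbb F_p[v_n^{\pm1}]$ for $h=n$.
* There is an exact monoidal functor from comodules at height $n+1$ to comodules at height $n$. It is the quotient by the $I_{n+1}$-power torsion comodules, and it takes $E(n+1)_*Y$ to $E(n)_*Y$.

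Put $d=n^2+n$. The number of cells in the next lemma is what will allow us to treat small primes.

**Lemma 4.1.** *There is a finite $p$-local spectrum $X$, with cells in even dimensions only and with the number of cells a power of $p$, such that*

$$\operatorname{Ext}^s(E_*X,M)=0\qquad\text{for all } s>d\text{ and all comodules }M.$$

*If $p>n+1$, one may take $X=S_{(p)}$.*

*Proof.* Write $H^s(M)=\operatorname{Ext}^s(E_*,M)$ and $W=E_*DX$, where $D$ is the Spanier–Whitehead dual. The group in question is $H^s(W\otimes M)$. It suffices to arrange that

$$H^s(W\otimes v_h^{-1}E_*/I_h)=0\qquad\text{for }s>h^2,\quad 0\le h\le n.\tag{6}$$

To see this, use the exact sequences

$$0\to E_*/I_h\to v_h^{-1}E_*/I_h\to E_*/(I_h,v_h^\infty)\to0.$$

The last term is a union of iterated extensions of shifts of $E_*/I_{h+1}$. By descending induction, $H^s(W\otimes E_*/I_h)=0$ for $s>d-h$. The general case then follows by extensions and filtered colimits.

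For $h=0$, condition (6) always holds. For $h\ge1$, let $\Gamma_h$ be the automorphism group of the Honda formal group of height $h$ over $\mathbb F_{p^h}$. For a finite spectrum $Y$ with even cells, let $V_h(Y)$ be its Morava $E_h$-homology in degree $0$, reduced modulo the maximal ideal. This is a symmetric monoidal functor to representations of $\Gamma_h$ over $\mathbb F_{p^h}$.

By the change of rings theorem [HSa], condition (6) holds if

$$H^s(\Gamma_h;V_h(DX)\otimes\chi)=0\qquad\text{for }s>h^2\tag{7}$$

for all one-dimensional representations $\chi$. An open subgroup of $\Gamma_h$ without $p$-torsion has $p$-cohomological dimension $h^2$, by theorems of Lazard and Serre. The group $\Gamma_h$ has $p$-torsion only when $p-1$ divides $h$. This settles the case $p>n+1$.

In general, let $Y=D(\mathbb{CP}^{m-1}_+)$, so that $V_h(Y)=\mathbb F_{p^h}[x]/x^m$. Choose $m$ so large that, for each $1\le h\le n$, the kernel $U_h$ of the action of $\Gamma_h$ on this ring is torsion-free. Let $q=p^{n!}$.

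Let $St$ be the Steinberg representation of $GL_m$ with highest weight

$$\lambda=(q-1)\cdot(m-1,\dots,1,0).$$

It has dimension $q^{m(m-1)/2}$, and its restriction to $GL_m(\mathbb F_q)$ is projective [Hu, Ch. 9]. It is a simple Weyl module, so it is the indecomposable tilting module of weight $\lambda$. The partition $\lambda$ has distinct parts and is thus $p$-regular. Hence $St$ is a direct summand of the $k$-th tensor power of the standard representation, where $k=|\lambda|$ [Do], [BK].

By Schur–Weyl duality, this summand is the image of an idempotent of $\mathbb F_p[\Sigma_k]$. Since $\mathbb Q[\Sigma_k]$ is split, the idempotent lifts to an idempotent $e\in\mathbb Z_{(p)}[\Sigma_k]$. Define $X$ by

$$DX=e\cdot Y^{\wedge k}_{(p)}.$$

Its homology is free, even, and of rank $q^{m(m-1)/2}$.

The representation $V_h(DX)$ is the restriction of $St$ to $\Gamma_h/U_h\subset GL_m(\mathbb F_{p^h})$, and is therefore projective over that group. So the Hochschild–Serre spectral sequence collapses, and the group in (7) is

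$$\big(V_h(DX)\otimes H^s(U_h;\chi)\big)^{\Gamma_h/U_h}.$$

This vanishes for $s>h^2$. □

## 5. The localization sequence

Let $\mathcal M$ be the category of hypercomplete $E$-based synthetic spectra, and let $\nu$ be the hypercompleted synthetic analogue. The letters $P,P'$ will denote finite spectra whose $E_*$-homology is projective. We recall the following from Pstrągowski [P, §4 and §5.1].

* (S1) $\mathcal M$ is stable, $p$-local and presentably symmetric monoidal. It has a separated $t$-structure, compatible with the tensor product, whose heart is the category of comodules. The object $\nu Y$ is connective, with $\pi_0\nu Y=E_*Y$. Every connective object receives a $\pi_0$-epimorphism from a sum of objects $\nu P$.
* (S2) The functor $\nu$ is symmetric monoidal on the spectra $P$. It preserves filtered colimits, and it preserves cofiber sequences that are short exact on $E_*$-homology. Also $\operatorname{Map}(\nu P,\nu Y)\simeq\operatorname{Map}(P,L_nY)$.
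* (S3) Put $\sigma=\nu S^1$. There is a map $\tau\colon\Sigma\sigma^{-1}\to\mathbf 1$ whose cofiber is the commutative algebra $C\tau=\pi_0\mathbf 1$. The category $\bar{\mathcal M}$ of $C\tau$-modules is the derived category of comodules, and $C\tau\otimes\nu P=E_*P$.
* (S4) Inverting $\tau$ gives a symmetric monoidal functor to $E$-local spectra, which takes $\nu Y$ to $L_nY$.

By (S3), the functor $f=C\tau\otimes-\colon\mathcal M\to\bar{\mathcal M}$ is a $1$-extension.

Define $\mathcal C_n\subset\mathcal M$ to be the thick subcategory generated by the $\nu P$. Define $\bar{\mathcal C}_n\subset\bar{\mathcal M}$ to be the thick subcategory generated by the $E_*P$.

**Lemma 5.1.** *The category $\mathcal M$ has dimension at most $d$, with generators $\nu(X\wedge P)$. If $p>n+1$, then $\mathcal C_n$ and $\bar{\mathcal C}_n$ are the compact objects of $\mathcal M$ and $\bar{\mathcal M}$.*

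*Proof.* Let $G$ range over the stated objects. The evaluation $X\wedge DX\wedge P\to P$ is surjective on $E_*$-homology, so (D1) follows from (S1). In particular, if $\pi_i\hom(G,Z)=0$ for all $G$, then $\pi_iZ=0$. Hence the objects $G$ generate $\mathcal M$.

For a comodule $M$, we have

$$\pi_{-s}\hom(G,M)=\operatorname{Ext}^s(E_*X,\ E_*DP\otimes M).$$

This vanishes for $s>d$ by Lemma 4.1, and it commutes with sums in $M$. So (D2) holds on bounded objects.

Let $Y$ be connective, and put $\hat Y=\lim_k\tau_{\le k}Y$. If $Z_k$ is the fiber of $\hat Y\to\tau_{\le k}Y$, then every $\hom(G,Z_k)$ is $(k+1-d)$-connective. By the first paragraph, so is $Z_k$. Thus $Y\to\hat Y$ is an isomorphism on homotopy objects, and hence an equivalence. This gives (D2) in general.

It follows that $\pi_i\hom(G,Y)$ depends only on $\tau_{[i,i+d]}Y$. So $\hom(G,-)$ commutes with sums, and $G$ is compact. For the last statement, take $X=S_{(p)}$. □

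**Lemma 5.2.** *The homotopy groups of $K(f)$ are $p$-power torsion.*

*Proof.* By Theorem 3.3 applied to $K'$, it is enough to show that $f$ induces an equivalence on $K$-theory after rationalizing the categories.

By (S2), the rationalization of $\nu(X\wedge P)$ is a finite sum of objects $\nu S^a_{\mathbb Q}$. These objects are therefore compact generators of the rationalized category. Rational comodules have no higher cohomology, so

$$\hom(\nu S^a_{\mathbb Q},\nu S^b_{\mathbb Q})\simeq\tau_{\ge0}\Sigma^{b-a}\mathbb Q.$$

This is zero for $b<a$ and is $\mathbb Q$ for $b=a$. Modulo $\tau$, the mapping spectrum is $\mathbb Q$ for $b=a$ and zero otherwise.

Thus both categories of compact objects have semi-orthogonal decompositions, indexed by $a\in\mathbb Z$, into copies of the perfect $\mathbb Q$-modules. The functor $f$ matches these decompositions. □

Let $\mathcal A$ be the abelian category of finitely generated comodules. It is noetherian, and $\sigma$ acts on it by shifting degrees. Write $M/(1+\sigma^{-1})$ for the cofiber of $1+\sigma^{-1}$ on a spectrum $M$, and put

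$$Q_n=K(\mathcal A)/(1+\sigma^{-1}).$$

**Proposition 5.3.** *There is a homotopy fiber sequence*

$$N_n\to K(L_nS)\to Q_n,$$

*compatible with the maps of the chromatic tower. Its maps on homotopy groups are $K_0(\mathcal C_n)$-linear.*

*Proof.* Let $\operatorname{nil}\subset\mathcal C_n$ be the thick subcategory generated by the objects $C\tau\otimes\nu P$. The map $\tau$ is nilpotent on each of its objects. Mapping spectra in $\mathcal C_n/\operatorname{nil}$ are therefore computed by the telescope of $\tau$. On generators this gives

$$\operatorname{colim}_k\ \Sigma^{-k}\hom(\nu P,\nu\Sigma^kP')\simeq\hom(P,L_nP'),$$

by (S2). So the quotient is, up to idempotent completion, the category of perfect $L_nS$-modules. We obtain a fiber sequence

$$K(\operatorname{nil})\to K(\mathcal C_n)\to K(L_nS).\tag{8}$$

For $h\geq 1$, the comodule $E_*/I_h$ is the cofiber of $v_{h-1}$ on $E_*/I_{h-1}$. By the filtration theorem of §4, both $\operatorname{nil}$ and $\bar{\mathcal C}_n$ therefore consist of exactly the bounded objects whose homotopy comodules are finitely generated. So both have a bounded $t$-structure with heart $\mathcal A$.

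The heart is noetherian, so the theorem of the heart holds for non-connective $K$-theory [Ba], [AGH]. Hence the forgetful functor induces equivalences

$$K(\mathcal A)\simeq K(\bar{\mathcal C}_n)\simeq K(\operatorname{nil}).$$

The composite $\bar{\mathcal C}_n\to\mathcal C_n\to\bar{\mathcal C}_n$ is tensor product with the $C\tau$-bimodule $C\tau\otimes C\tau$. This bimodule has two non-zero homotopy objects, and its Postnikov sequence is

$$\Sigma^2\sigma^{-1}C\tau\to C\tau\otimes C\tau\to C\tau.$$

By additivity, the composite induces $1+\sigma^{-1}$ on $K(\mathcal A)$. So (8) maps to the cofiber sequence defining $Q_n$, by an equivalence on the left-hand terms. Taking fibers gives the stated sequence. All the functors used are $\mathcal C_n$-linear.

It remains to vary $n$. By the last fact recalled in §4, an $E(n+1)_*$-projective finite spectrum is $E(n)_*$-projective, and an $E(n+1)_*$-surjection is an $E(n)_*$-surjection. Left Kan extension along the resulting map of sites is a symmetric monoidal functor which preserves the objects $\nu P$ and the map $\tau$. It preserves connectivity, so it passes to hypercompletions.

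After inverting $\tau$, this functor is $L_n$. On hearts it induces the quotient functor of §4. It is $t$-exact modulo $\tau$ on finitely generated comodules, since it respects the cofiber sequences defining the $E_*/I_h$. Each step above is natural for this functor. □

## 6. Proof of the main theorem

We first identify $Q_n$. The exact functor $M\mapsto E_*\otimes M$ defines a map $K(\mathbb Z_{(p)})\to Q_n$.

**Lemma 6.1.** *This map extends to an equivalence $K(\mathbb Z_{(p)})\vee\Sigma K(\mathbb F_p)\simeq Q_n$. The map*

$$Q_{n+1}/K(\mathbb Z_{(p)})\to Q_n/K(\mathbb Z_{(p)})$$

*is zero on homotopy groups.*

*Proof.* Let $\mathcal A_h\subset\mathcal A$ consist of the $I_h$-power torsion comodules, with $\mathcal A_{n+1}=0$. Put $\Lambda=\mathbb Z[\sigma^{\pm1}]$.

By §4, the category $\mathcal A_h/\mathcal A_{h+1}$ has finite length, and its simple objects are the shifts of $E_*/I_h$. The graded endomorphism ring of this object is $\mathbb F_p[v_h^{\pm1}]$ for $h\ge1$ and $\mathbb Q$ for $h=0$. Dévissage [Q] gives

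$$K_*(\mathcal A_h/\mathcal A_{h+1})\cong K_*(\mathbb F_p)\otimes\Lambda/(1-\sigma^{|v_h|})\qquad(h\ge1).$$

For $h\geq 1$, tensoring with $E_*/I_h$ defines a map $K_*(\mathbb F_p)\otimes\Lambda\to K_*(\mathcal A_h)$. It surjects onto the group just displayed, so the localization sequences are short exact. By additivity, $1-\sigma^{|v_h|}$ times this map is the corresponding map for $E_*/I_{h+1}$. Descending induction and the five lemma now give

$$K_*(\mathcal A_1)\cong K_*(\mathbb F_p)\otimes\Lambda/(q_n),\qquad q_n=\prod_{h=1}^n(1-\sigma^{|v_h|}).$$

The abelian group $\Lambda/(q_n)$ is free. Since $|v_h|$ is even, $1+\sigma$ divides $q_n$. So the cokernel and the kernel of $1+\sigma^{-1}$ on $\Lambda/(q_n)$ are infinite cyclic, generated by $1$ and by $q_n/(1+\sigma)$ respectively.

By dévissage we may replace $\mathcal A_1$ by the comodules killed by $p$. Then $K(\mathcal A_1)/(1+\sigma^{-1})$ is a $K(\mathbb F_p)$-module. By the calculation above it is free, on generators of degrees $0$ and $1$.

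The functor $E_*\otimes-$ takes finitely generated graded $\mathbb Z_{(p)}$-modules to $\mathcal A$. It is an equivalence modulo $p$-power torsion objects. Comparing localization sequences and dividing by $1+\sigma^{-1}$, we get a homotopy pushout

$$\begin{array}{ccc}K(\mathbb F_p)&\to&K(\mathbb Z_{(p)})\\ \downarrow&&\downarrow\\ K(\mathcal A_1)/(1+\sigma^{-1})&\to&Q_n.\end{array}$$

The left-hand map is the inclusion of the free summand generated in degree $0$. This proves the first assertion.

The homotopy of $Q_n/K(\mathbb Z_{(p)})$ is thus identified with the kernel of $1+\sigma^{-1}$ on $K_{*-1}(\mathcal A_1)$. The map from height $n+1$ to height $n$ is induced by the projection $\Lambda/(q_{n+1})\to\Lambda/(q_n)$. It kills the generator

$$\frac{q_{n+1}}{1+\sigma}=q_n\cdot\frac{1-\sigma^{|v_{n+1}|}}{1+\sigma}.$$

This proves the second assertion. □

Proposition 5.3 and Lemma 6.1 give the fiber sequence of the Main Theorem. We turn to the three numbered statements.

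*Proof of (2).* If $p>n+1$, then $N_n=K(f)$ by Lemma 5.1. Apply Theorem 1.1 with $d=n^2+n$.

*Proof of (1).* The compact objects $\mathcal M^\omega$ form a tensor ideal of $\mathcal C_n$ containing $\nu X$. Hence the class $x=[\nu X]\in K_0(\mathcal C_n)$ annihilates $K_*(\mathcal C_n/\mathcal M^\omega)$. For the same reason it annihilates $K_*(\bar{\mathcal C}_n/\bar{\mathcal M}^\omega)$. So $x^2$ annihilates the homotopy of the cofiber of $K(f)\to N_n$. By Lemma 5.2,

$$x^2\cdot\pi_*N_n[1/p]=0.$$

On the other hand, $\sigma$ acts on $K_*(L_nS)$ as suspension, that is, as $-1$. Also $(1+\sigma)^2$ annihilates $\pi_*Q_n$. By Proposition 5.3,

$$(1+\sigma)^3\cdot\pi_*N_n=0.$$

The cells of $X$ are even, so its skeletal filtration is exact on $E_*$-homology. By (S2), $x$ is a sum of even powers of $\sigma$, one for each cell. The number of cells is a power $p^a$, so

$$x\equiv p^a\pmod{1+\sigma}.$$

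Thus $x$ acts on $\pi_*N_n[1/p]$ both invertibly and nilpotently. These groups therefore vanish.

*Proof of (3).* The unit of $\mathcal C_n$ gives a lift $K(S_{(p)})\to K(\mathcal C_n)$ of the map to $K(L_nS)$. The endomorphisms of the unit of $\bar{\mathcal C}_n$ have connective cover $\mathbb Z_{(p)}$. So the composite $K(S_{(p)})\to Q_n$ is linearization followed by the map of Lemma 6.1, compatibly in $n$.

Linearization $K(S_{(p)})\to K(\mathbb Z_{(p)})$ becomes an equivalence after inverting $p$. This holds because $K'$ is $\infty$-truncating and both rings rationalize to $\mathbb Q$.

By (1), the cofiber of $K(S_{(p)})[1/p]\to K(L_nS)[1/p]$ is therefore $\big(Q_n/K(\mathbb Z_{(p)})\big)[1/p]$. By Lemma 6.1, the maps in this tower of cofibers are zero on homotopy groups. The tower is thus pro-trivial in each degree, and its homotopy limit vanishes. This finishes the proof of the Main Theorem. □
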